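\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Sig}{\Sigma}
\newcommand{\fus}{\circledast}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
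\newtheorem{example}{Example}[section]

\begin{document}
\title[Skein modules and flat connections]{Skein modules and compact moduli spaces of flat connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the dimension of the generic skein module of a closed oriented
3-manifold, for a compact simple simply connected group $G$, is at least the
number of components of its moduli space of flat $G$-connections. In
particular, skein modules never vanish. As an application we prove that $S^3$
is the only rational homology sphere whose Kauffman bracket skein module is
one-dimensional. The method is to
express quantum invariants, for every $G$, by finite dimensional oscillatory
integrals.
\end{abstract}

\maketitle
\sloppy

\section{Introduction}

Our aim is to bound the size of the skein module of a 3-manifold from below,
in terms of flat connections with compact structure group.

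Let $Y$ be a closed, connected, oriented 3-manifold and $G$ a compact, simple,
simply connected Lie group. The skein module of $Y$ is spanned by ribbon graphs
in $Y$, colored by representations of the quantum group of $G$ at a generic
parameter, modulo the relations that hold in a ball. We write $d_G(Y)$ for its
dimension. For $G=\SU(2)$ this is the Kauffman bracket skein module over
$\Q(A)$. Gunningham, Jordan and Safronov \cite{GJS} proved that $d_G(Y)$ is
finite.

Lower bounds are delicate. The classical limit of the skein module is the ring
of functions on the character variety, but these functions may come from
torsion, which is lost at a generic parameter. Gilmer and Masbaum \cite{GM}
obtained lower bounds in examples by evaluating links at roots of unity.
Detcherry, Kalfagianni and Sikora \cite{DKS} showed that $d_{\SU(2)}(Y)\ge1$
for rational homology spheres. They also computed $d_{\SU(2)}(Y)$ as a number
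of characters, assuming that the character scheme is reduced and that the skein
module over $\Q[A^{\pm1}]$ satisfies a finiteness condition. A relation with
sheaves of vanishing cycles was proposed in \cite{GJS}, see also \cite{GuS}.
Two basic questions remain from this work: whether the skein module of a closed
manifold can vanish, and whether it recognizes the 3-sphere.

In this paper we answer both. With no assumption on $Y$ we prove that
\begin{equation}\label{main}
d_G(Y)\ \ge\ \#\,\pi_0\big(\Hom(\pi_1Y,G)/G\big)\ \ge\ 1
\end{equation}
(Theorem \ref{th:bound}). We deduce that a rational homology sphere with
$d_{\SU(2)}(Y)=1$ is $S^3$ (Theorem \ref{th:sphere}).

To prove \eqref{main} we split the Reshetikhin-Turaev invariant of a graph in
$Y$, at large level, into one piece for each component of the moduli space. The
obstacle is that the moduli space of a Heegaard surface is singular. We get
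around it by adding two handles. In the theory of Alekseev, Malkin and Meinrenken
\cite{AMM} this moduli space is the reduction of a fusion
product of doubles, one for each handle. After fusion with two more doubles, every flat connection
on $Y$ is represented by a smooth point, and the quantum invariants change by a
factor that can be divided out. Goldman flows, related to the twist automorphism of \cite{AMM}, then
control the action of the mapping class group. Related devices for removing
reducible connections are the extended moduli space of Jeffrey \cite{J} and the
connected sums of Kronheimer and Mrowka \cite{KM}.

On the way we obtain a complete asymptotic expansion of the invariants for
every $G$ (Theorem \ref{th:expansion}). It has the form predicted by Witten
\cite{W}, except that logarithms are allowed. For earlier expansions see
\cite{AH} (Seifert homology spheres, $G=\SU(2)$) and \cite{Ch,AP} (mapping
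tori, when the moduli space is smooth). The idea of treating curve operators as
semiclassical operators is taken from Charles-March\'e \cite{CM},
March\'e-Paul \cite{MP} and Detcherry \cite{D}. Unlike these authors we use no
formulas for matrix elements, and build the calculus from the skein relations.

Section 2 collects the facts from quantum topology that we need, and Section 3
describes the fusion construction. In Section 4 we set up a symbol calculus,
and in Section 5 we study Lagrangian states. The asymptotic expansion is
derived in Section 6, and the results on skein modules in Section 7. The
Appendix contains a non-vanishing lemma for oscillatory integrals.

\section{Skein modules and quantum invariants}

In this section we fix notation and list known results.

\subsection{Skein modules}
We normalize the inner product on the Lie algebra so that long roots have
square length $2$, and the exponential map of a maximal torus so that its
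kernel is the coroot lattice. For a level $k$ put $\kappa=k+h^\vee$ and
$\hbar=1/(2\pi\kappa)$. The quantum parameter is $e^{2\pi i/\kappa}$. Let $R$
be the ring of convergent power series in $\hbar$. The finite dimensional
representations of the quantum group form a ribbon category over $R$, which
reduces at $\hbar=0$ to the category of representations of $G$. Let $\Sk(W)$ be
the corresponding skein module of an oriented 3-manifold $W$. Then $d_G(Y)$ is
the rank of the $R$-module $\Sk(Y)$. For a surface $F$ we write $\Sk(F)$ for
the algebra $\Sk(F\times[0,1])$.

Let $X(W)$ be the scheme of $G^\C$-characters of $\pi_1W$ and $\Oc(W)$ its
coordinate ring. It contains the compact moduli space
$M(W)=\Hom(\pi_1W,G)/G$. We use the following facts \cite{P,AMR,RS,GJS}.
\begin{itemize}
\item[(S1)] If $W$ is a handlebody or a thickened surface, evaluation on flat
connections defines a surjection $\sigma:\Sk(W)\to\Oc(W)$ with kernel
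$\hbar\Sk(W)$.
\item[(S2)] Attaching 2-handles divides the skein module by handle slides, and
attaching 3-handles does not change it. Hence, if 2-handles are attached to
both ends of $F\times[0,1]$, the result has skein module $\Sk(F)/(I_0+I_1)$,
where $I_0,I_1$ are the kernels for the two ends separately.
\item[(S3)] On a closed surface, $[a,b]=\frac{\hbar}{i}c$ for an element $c$
with $\sigma(c)=\{\sigma(a),\sigma(b)\}$. This is the bracket of the
Atiyah-Bott form $\omega$, whose sign we fix by this formula.
\end{itemize}

\subsection{Operators}
From now on vectors, operators and numbers are sequences, defined for large
$\kappa$. A sequence is {\em moderate} if it is $O(\hbar^{-m})$ for some $m$,
and {\em negligible} if it is $O(\hbar^m)$ for all $m$. We write $\equiv$ for
equality up to negligible terms. Let $\E$ be the group of numerical sequences
with an asymptotic expansion $c_0+c_1\hbar+\cdots$, where $c_0\ne0$. The
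framing anomaly lies in $\E$.

The Reshetikhin-Turaev theory is unitary \cite{T,K,We}. It assigns to a closed
surface $\Sig$ a Hilbert space $V$ of moderate dimension, with the following
properties.
\begin{itemize}
\item[(Q1)] The algebra $\Sk(\Sig)$ acts on $V$, each element by a bounded
sequence. The adjoint of $a$ is given by an element with symbol
$\overline{\sigma(a)}$ on $M(\Sig)$. Every free homotopy class contains a knot
whose operator, for the color $E$, has norm at most $\dim E$.
\item[(Q2)] A mapping class $\phi$ acts by a unitary $\hat\phi$ with
$\hat\phi a\hat\phi^{-1}=\phi(a)$. The group law holds up to factors in $\E$.
\item[(Q3)] A simple closed curve $c$ gives a splitting $V=\bigoplus
V^\lambda$ over the weights of level $k$. Put $\xi=(\lambda+\rho)/\kappa$. On
$V^\lambda$ the curve $c$, suitably oriented and colored by $E$, acts as
$\chi_E(\exp\xi)$. The Dehn twist acts as $e^{\pm\pi i\kappa|\xi|^2}$, up to a
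factor in $\E$ independent of $\lambda$.
\item[(Q4)] Suppose $c$ separates $\Sig$ into $\Sig_1$ and $\Sig_2$. Then
$V^0=V_1\otimes V_2$, where $V_i$ belongs to the closed-up surface $\Sig_i$.
Skeins and mapping classes in $\Sig_i$ act on $V^0$ through $V_i$. The
compression to $V^0$ of any $b\in\Sk(\Sig)$ is a finite sum $\sum b_i\otimes
b_i'$ with $b_i\in\Sk(\Sig_1)$, $b_i'\in\Sk(\Sig_2)$.
\item[(Q5)] A handlebody $H$ of genus $m$ bounding $\Sig$ defines a unit vector
$\psi\in V$, and $a\psi$ depends only on the class of $a$ in $\Sk(H)$. Moreover
$\la a\psi,\psi\ra$ tends to the Haar integral of $\sigma(a)$ over
$M(H)=G^m/G$.
\end{itemize}
Let us comment on these statements. A fixed graph involves finitely many
weights, so it can be specialized for large $\kappa$. Its operator is a product
of braids, which act unitarily, and of coupons, whose adjoints are computed in
the category and depend analytically on $\hbar$. The knot in (Q1) is a cup
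followed by a braid and a cap. For the last claim of (Q4), fuse the strands
crossing $c$; only the trivial color survives the compression. For the last
claim of (Q5), expand $\sigma(a)$ by the Peter-Weyl theorem. A graph crossing a
meridian disk in one non-trivial irreducible color is orthogonal to $\psi$, and
its symbol has integral zero.

\section{Fusion with two doubles}\label{sec:fusion}

A quasi-Hamiltonian $G$-space has a moment map with values in $G$, and the
moment map of a fusion product is the product of the moment maps. The basic
example is the double $\D(G)=G^2$, with the commutator as moment map. By
\cite[Section 9]{AMM}, the moduli space of a closed surface is the reduction
\[
M(\Sig)=\big(\D(G)\fus\cdots\fus\D(G)\big)_e ,
\]
with one factor for each handle.

Choose a Heegaard splitting of $Y$ of genus $g\ge1$. Then $M(Y)$ lies in the
reduction of $g$ doubles, and it always meets the singular locus. We therefore
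add two factors. Let $\Sig=\Sig_1\cup\Sig_2$, where $\Sig_1$ has genus $g$,
$\Sig_2$ has genus $2$, and both have one boundary circle. Let $H$ be the
boundary connected sum of handlebodies of genus $g$ and $2$. The gluing map of
the splitting gives a mapping class $\phi$ supported in $\Sig_1$. The
handlebodies $H$ and $\phi(H)$ form a splitting of
$Y'=Y\#(S^1\times S^2)\#(S^1\times S^2)$.

Let $M^0\subset M(\Sig)$ be the open set of points whose stabilizer is the
center of $G$. Put $L=M(H)\cap M^0$ and $n=(g+1)\dim G$.

\begin{prop}\label{pr:geometry}
The space $M^0$ is a connected and simply connected real analytic symplectic
manifold of dimension $2n$, and $L$ is a connected Lagrangian submanifold.
Along $M^0$ and $L$ the schemes $X(\Sig)$ and $X(H)$ are smooth, of complex
dimensions $2n$ and $n$.
\end{prop}

\begin{proof}
The moment map is a submersion at points with finite stabilizer, and the
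reduction is symplectic \cite[Proposition 4.1, Theorem 5.1]{AMM}. The complex
statements, and the fact that $L$ is Lagrangian, are contained in \cite{G}. The
space $L$ is the principal orbit stratum of $G^{g+2}/G$, so it is connected.
Finally, by Ramanathan's theorem $M^0$ is the space of regularly stable
$G^\C$-bundles, which is connected and simply connected in genus at least $3$
\cite{BMP}.
\end{proof}

The Chern-Simons construction \cite{F} gives a principal $\R/\Z$-bundle $P\to
M^0$ with a connection of curvature $\omega$. The mapping class group acts on
$P$, and $H$ defines a horizontal section $s$ over $L$. At a point of
$L\cap\phi L$ the difference $s-\phi s$ is the Chern-Simons invariant of the
corresponding connection on $Y'$; this fixes our sign for that invariant. It
equals the invariant of the restriction to $Y$, and is constant on each
component of $M(Y)$. Let $\CS(Y)\subset\R/\Z$ be the finite set of its values.

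Choose self-adjoint elements $a_1,\ldots,a_d\in\Sk(\Sig)$ whose symbols $y_j$
generate $\Oc(\Sig)$. They embed $M(\Sig)$ in $\R^d$. We include among them
such families for $\Sig_1$ and for $\Sig_2$, and call their symbols the
variables of $\Sig_1$ and $\Sig_2$. Fix a smooth function $\alpha\ge0$ of the
variables of $\Sig_2$ with two properties. Its support meets $M(\Sig_2)=G^4/G$
only in points with central stabilizer, and it is positive at some point with
trivial holonomy around the two meridians. We then have:
\begin{itemize}
\item[(F1)] The set $\supp\alpha\cap M(\Sig)$ is a compact subset of $M^0$.
\item[(F2)] Restriction to $\Sig_1$ maps $L\cap\phi L$ to $M(Y)$. Every point
of $M(Y)$ is the image of a point at which $\alpha>0$.
\end{itemize}

\section{Symbol calculus}

In this section we show that over $M^0$ the skein operators behave like
pseudodifferential operators. For $f\in C^\infty(\R^d)$ define
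\[
\Op(f)=\int\hat f(\zeta)\,e^{i\zeta_1a_1}\cdots e^{i\zeta_da_d}\,d\zeta,
\qquad\mbox{where}\quad f(y)=\int\hat f(\zeta)e^{i\zeta\cdot y}\,d\zeta .
\]
Only the values of $f$ on a fixed cube matter, so we may first cut $f$ off. For
a polynomial $p$, the operator $\Op(p)$ is an ordered polynomial in the $a_j$.
By (S1) and (Q1), every $a\in\Sk(\Sig)$ has an expansion in operator norm
\begin{equation}\label{polyexp}
a\sim\sum_{m\ge0}\hbar^m\Op(p_m),
\end{equation}
where the $p_m$ are polynomials and $p_0$ is any representative of $\sigma(a)$.

\begin{lemma}\label{lem:product}
There are bidifferential operators $B_m$ and differential operators $D_m$ with
\[
\Op(f)\Op(f')\sim\sum\hbar^m\Op(B_m(f,f')),\qquad
\Op(f)^*\sim\sum\hbar^m\Op(D_m\bar f).
\]
Here $B_0(f,f')=ff'$, $D_0=1$, and $B_m(1,f)=B_m(f,1)=0$ for $m>0$. On $M^0$ we
have $B_1(f,f')-B_1(f',f)=-i\{f,f'\}$. The remainders are bounded by finitely
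many derivatives of $f$ and $f'$.
\end{lemma}

\begin{proof}
Call a product of factors $e^{ita_j}$ and $a_j$ a word. Its frequency is the
vector whose $j$th entry is the sum of the $t$ occurring with $a_j$. We have
\[
[e^{ita},b]=it\int_0^1e^{iuta}\,[a,b]\,e^{i(1-u)ta}\,du .
\]
So exchanging two adjacent factors changes a word by an average of words of the
same frequency, with one commutator $[a_j,a_l]$ inserted, times a monomial of
degree at most $2$ in the $t$. Expand each commutator by \eqref{polyexp},
starting at order $\hbar$, and put the factors in order. After $N$ rounds we
find that $\Op(e^{i\zeta\cdot y})\Op(e^{i\zeta'\cdot y})$ equals
\[
\sum_{m<N}\hbar^m\Op\big(b_m(y,\zeta,\zeta')e^{i(\zeta+\zeta')\cdot y}\big)
+O\big(\hbar^N(1+|\zeta|+|\zeta'|)^{2N}\big),
\]
with polynomials $b_m$. Now integrate against $\hat f(\zeta)\hat f'(\zeta')$.
If $[a_j,a_l]=\hbar\Op(c_{jl})+O(\hbar^2)$, the first correction is
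$B_1(f,f')=\sum_{j>l}c_{jl}\,\partial_jf\,\partial_lf'$, and (S3) applies. The
adjoint is a product in reverse order, and is treated in the same way.
\end{proof}

\begin{lemma}\label{lem:spectrum}
There is a compact set $Z$ with $M(H)\subset Z\subset M(\Sig)$ such that
$\limsup\|\Op(f)\|=\max_Z|f|$ for all $f$. If $f$ vanishes near $M(\Sig)$ then
$\Op(f)\equiv0$.
\end{lemma}

\begin{proof}
In the $C^*$-algebra of bounded sequences modulo null sequences the $a_j$
commute. Let $Z$ be their joint spectrum. A point of $Z$ defines a character of
$\Oc(\Sig)$, hence a completely reducible homomorphism $\pi_1\Sig\to G^\C$. Its
traces are bounded by (Q1), so it is conjugate into $G$. Thus
$Z\subset M(\Sig)$, and (Q5) gives $M(H)\subset Z$.

If $f$ vanishes near $M(\Sig)$, choose $\chi$ vanishing on $M(\Sig)$ and equal
to $1$ near $\supp f$. Then $\Op(f)\equiv\Op(\chi)\Op(f)$ and
$\|\Op(\chi)\|\to0$. Hence $\Op(f)\equiv0$.
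\end{proof}

Let $\Psi$ be the algebra of sequences $C\sim\sum\hbar^m\Op(f_m)$ for which all
the sets $\supp f_m\cap M(\Sig)$ lie in one compact subset of $M^0$. It is
stable under multiplication by skeins and by all $\Op(f)$.

\begin{prop}[Symbols]\label{pr:symbols}
Modulo negligible operators, $\Psi$ is $*$-isomorphic to the algebra of
compactly supported formal series for a differential star product with
involution on $(M^0,\omega)$. The algebra $\Psi$, principal symbols and
supports do not depend on the generators $a_j$. In particular they are
equivariant under the mapping class group.
\end{prop}

\begin{proof}
Suppose first that $f$ vanishes on $M(\Sig)$ and is supported near a point of
$M^0$. There $M^0$ is cut out by polynomials $r_j$ which vanish in $\Oc(\Sig)$
and have independent differentials. Write $f=\sum r_jf_j$ by Hadamard's lemma.
By \eqref{polyexp}, $\Op(r_j)$ has an expansion starting at order $\hbar$. So
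Lemma \ref{lem:product} gives $\Op(f)\in\hbar\Psi$, with coefficients whose
jets along $M^0$ depend linearly on finite jets of $f$.

Fix a linear extension of functions from $M^0$ to $\R^d$, using a tubular
neighborhood. By the above, a partition of unity and Lemma \ref{lem:spectrum},
every element of $\Psi$ is the quantization of a formal series on $M^0$.
Products and adjoints of such series are given by differential operators.

The series is unique provided $M^0\subset Z$. Let $K$ be the self-adjoint part
of $\Op(h)$, for a real function $h\in C_c^\infty(M^0)$. Lemma
\ref{lem:product} and Duhamel's formula show that conjugation by
$e^{itK/\hbar}$ moves principal symbols along the Hamiltonian flow of $h$, with
error $O(\hbar)$. Conjugation preserves norms, so $Z\cap M^0$ is invariant
under all such flows. It contains $L$, hence it is all of $M^0$.

Finally, enlarging the set of generators gives an algebra $\Psi'\supset\Psi$
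with the same principal symbols. Thus $\Psi'=\Psi+\hbar\Psi'$, and
$\Psi'=\Psi$ by asymptotic summation.
\end{proof}

We can now use the usual microlocal language. An operator is invertible near a
point where its principal symbol is non-zero. A relation holds {\em near}
$x\in M^0$ if it holds after multiplication by all operators supported in some
neighborhood of $x$.

\section{Lagrangian states}

In this section we compare $V$ locally with $L^2(\R^n)$. We write $f^w$ for the
Weyl quantization of a symbol on $\R^{2n}$, and refer to \cite{GS,Zw} for the
standard semiclassical calculus.

\subsection{Charts}

\begin{definition}
A {\em chart} consists of a ball $\Omega\subset M^0$ with Darboux coordinates
$(q,p)$, a trivialization of $P|_\Omega$ with connection form $dt-p\,dq$, and a
bounded operator $B:V\to L^2(\R^n)\otimes V$, such that:
\begin{itemize}
\item[(C1)] $B^*B\equiv1$ near every point of $\Omega$.
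\item[(C2)] The relation $BC\equiv(f^w\otimes1)B$ defines a $*$-isomorphism,
preserving principal symbols, between the operators $C\in\Psi$ and the formal
symbols $f$ that are supported in $\Omega$.
\end{itemize}
\end{definition}

\begin{prop}
Any Darboux coordinates centered at $x\in M^0$ belong to a chart on some
neighborhood of $x$.
\end{prop}

\begin{proof}
On a Darboux ball every differential star product is equivalent to the Moyal
product \cite{GR}. The involution then becomes complex conjugation composed
with an automorphism $\theta=1+O(\hbar)$. Conjugating by $\theta^{1/2}$ removes
$\theta$. We get a $*$-homomorphism $f\mapsto C_f\in\Psi$ from the Moyal
algebra of the ball.

Consider $f\otimes f'\mapsto f^w\otimes C_{f'}$. By Fourier expansion and the
remainder estimates, it extends to a $*$-homomorphism from the Moyal algebra of
the product of two balls. Let $K$ be a self-adjoint quantization of a real
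function equal to $\frac{\pi}{4}|z-z'|^2$ near the origin, and put
$S=e^{iK/\hbar}$. The time one flow of this quadratic function exchanges $z$
and $z'$. For quadratic functions the Moyal and Poisson brackets agree.
Duhamel's formula therefore gives
\[
S\,(f^w\otimes C_{f'})\equiv(f'^{\,w}\otimes C_f)\,S
\]
for $f,f'$ supported near the origin. Let $\chi$ be such a function, equal to
$1$ on a smaller ball $\Omega$. Let $e\in L^2(\R^n)$ be the normalized Gaussian
at the origin, and define
\[
Bv=S(e\otimes C_\chi v).
\]
Then $B^*B=C_\chi^*C_\chi$, which gives (C1). Since $\chi^we\equiv e$, for $f$
supported in $\Omega$ both $BC_fv$ and $(f^w\otimes1)Bv$ are
$\equiv(f^w\otimes C_\chi)S(e\otimes v)$. This gives (C2).
\end{proof}

\begin{lemma}\label{lem:wkb}
Let $x\in\R^{2n}$, and let $V'$ be a sequence of Hilbert spaces.
\begin{enumerate}
\item Let $f_1,\ldots,f_n$ be formal symbols whose principal parts vanish on
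$\{p=dS(q)\}$ and have independent differentials at the point $x$ of this
graph. If $u\in L^2(\R^n)\otimes V'$ is moderate and $f_j^wu\equiv0$ near $x$,
then $u\equiv a(q,\hbar)e^{iS/\hbar}\otimes v$ near $x$. Here $v$ is moderate
and $a\sim a_0+a_1\hbar+\cdots$ with $a_0\ne0$.
\item A moderate operator on $L^2(\R^n)\otimes V$ which commutes near $x$ with
all $f^w\otimes1$ is $\equiv1\otimes\Gamma$ near $x$, for a moderate operator
$\Gamma$ on $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Multiplying by $e^{-iS/\hbar}$ we may assume $S=0$ and $x=0$. By Hadamard's
lemma and induction on the order in $\hbar$, the left ideal generated by the
$f_j$ contains symbols $p_j-\hbar b_j(q,\hbar)$. So $u$ is locally negligible
off $p=0$. After applying a cutoff to $u$, the functions $(\partial_j-ib_j)u$
and all their derivatives are negligible for small $q$. Integrating along rays
gives
\[
u(q)\equiv\exp\Big(i\int_0^1q\cdot b(tq,\hbar)\,dt\Big)\,u(0).
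\]

2. Cut the operator off near $x$. Its kernel is a moderate function with values
in $\operatorname{End}V$, because $\dim V$ is moderate. It is annihilated
microlocally by $q_j-q_j'$ and $\partial_{q_j}+\partial_{q_j'}$. After a linear
symplectic change of variables this is the case $b_j=0$ of the first part.
\end{proof}

\subsection{The type of a state}
Let $\Lambda\subset M^0$ be a Lagrangian submanifold with a horizontal section
$s'$ of $P$. An {\em elementary state} for $(\Lambda,s')$ in a chart is a
Lagrangian distribution of order zero, with an expansion in powers of $\hbar$
and non-vanishing principal symbol, whose phase is normalized by $s'$. If
$\Lambda=\{p=dS\}$ and $s'$ is given by $t=S(q)$, these are the functions
$a(q,\hbar)e^{2\pi i\kappa S}$ with $a_0\ne0$.

Consider two charts $i,j$ near a point $x$. They give a local $*$-isomorphism
of Moyal algebras, and a lift of the change of coordinates to $P$. These data
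are implemented by a microlocally unitary Fourier integral operator $F_{ji}$,
which takes elementary states to elementary states. To obtain it, quantize the
lifted canonical transformation, and use that a local automorphism
$1+O(\hbar)$ of the Moyal algebra is inner. The operator $F_{ji}$ is unique up
to $\E$, since two choices differ by a central symbol.

By Lemma \ref{lem:wkb}, applied to $F_{ji}^*B_jB_i^*$,
\[
B_jB_i^*\equiv F_{ji}\otimes\Gamma_{ji}\quad\mbox{near }x.
\]
Up to $\E$ the operators $\Gamma_{ji}$ are locally constant in $x$. Take
$F_{ii}=1$. Then (C1) gives
\[
\Gamma_{ji}^*\Gamma_{ji}\equiv\Gamma_{ii},\qquad
\Gamma_{lj}\Gamma_{ji}\equiv\epsilon\,\Gamma_{li}\quad(\epsilon\in\E).
\]
Let $\Hc_i$ be the set of moderate $v\in V$ with $\Gamma_{ii}v\equiv v$, modulo
negligible vectors and multiplication by $\E$. The maps
$\Gamma_{ji}:\Hc_i\to\Hc_j$ are bijections and form a cocycle. They define a
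covering space of $M^0$, which is trivial by Proposition \ref{pr:geometry}. We
identify all its fibers with one set $\Hc$. Up to $\E$ and negligible terms,
the sequence $\|v\|^2$ depends only on the class of $v$ in $\Hc$.

\begin{definition}
A moderate $u\in V$ has {\em type} $(\Lambda,s',\eta)$ at $x\in\Lambda$ if in
some chart $Bu\equiv w\otimes v$ near $x$, where $w$ is an elementary state for
$(\Lambda,s')$ and $v$ represents $\eta\in\Hc$.
\end{definition}

The same then holds in every chart. Given $u$, $\Lambda$ and $s'$, the class
$\eta$ is unique, as one sees by pairing with a second elementary state
supported close to $x$. Hence $\eta$ is locally constant along $\Lambda$. Every
type occurs: take $u=B^*(w\otimes v)$.

\subsection{Action of the mapping class group}
A mapping class $\gamma$ transports charts, by $B\mapsto B\hat\gamma^{-1}$. By
(Q2) this defines an action of the mapping class group on $\Hc$, commuting with
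multiplication by sequences of modulus one. If $u$ has type $(\Lambda,s',\eta)$
at $x$, then $\hat\gamma u$ has type $(\gamma\Lambda,\gamma s',\gamma\eta)$ at
$\gamma x$.

\begin{theorem}\label{th:trivial}
The mapping class group acts trivially on $\Hc$.
\end{theorem}

\begin{proof}
Let $T$ be the Dehn twist about a non-separating curve $c$. Choose $x\in M^0$
where the holonomy around $c$ is conjugate to $\exp\xi_0$, with $\xi_0$ in the
interior of the alcove. The fundamental characters separate the points of the
alcove and are an immersion at $\xi_0$. Add the real and imaginary parts of the
corresponding curve operators to the generators. Choose a real function $h$ of
these variables which equals $\pm\frac12|\xi|^2$ near $\xi_0$. By (Q3),
$K=\Op(h)$ is self-adjoint, and for the appropriate sign
\[
\hat Tu\equiv\epsilon\,e^{-iK/\hbar}u\qquad(\epsilon\in\E)
\]
for all $u$ localized near $x$. The Hamiltonian flow of $h$ is a Goldman flow.
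It does not change stabilizers, so it is complete on $M^0$. By Egorov's theorem
its time one map agrees with $T$ near $x$. This is the description of the Dehn
twist by the twist automorphism, \cite[Theorem 4.5, Remark 7.2]{AMM}.

Let $u$ be localized near $x$ and of type $(\Lambda,s',\eta)$. For short times,
Duhamel's formula shows that $e^{-itK/\hbar}$ acts in a chart as
$e^{-itf^w/\hbar}\otimes1$, where $f$ is the symbol of $K$, cut off inside the
chart. The first factor takes elementary states to elementary states. Following
the trajectory of $x$ through finitely many charts, we find that $\hat Tu$ has
type $(T\Lambda,s'',\eta)$, for a horizontal section $s''$ independent of
$\eta$. It also has type $(T\Lambda,Ts',T\eta)$. Two horizontal sections differ
by a constant, so there is $t\in\R/\Z$ with $T\eta=e^{2\pi i\kappa t}\eta$ for
all $\eta$.

The mapping class group is generated by such twists, so it acts through an
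abelian quotient. In genus at least $3$ it is perfect \cite{FM}.
\end{proof}

\section{Asymptotic expansion}

We now apply these results to the vector $\psi$ of the handlebody $H$.

\begin{lemma}\label{lem:psi}
The vector $\psi$ is negligible near every point of $M^0\setminus L$. There is
$\eta\in\Hc$ such that $\psi$ has type $(L,s,\eta)$ at all points of $L$, and
$\hat\phi\psi$ has type $(\phi L,\phi s,\eta)$ at all points of $\phi L$.
\end{lemma}

\begin{proof}
Let $r\in\Oc(\Sig)$ vanish in $\Oc(H)$, and let $\sigma(a)=r$. The map
$\Sk(\Sig)\to\Sk(H)$ is onto, so by (S1) $a$ has the same image as $\hbar a'$
for some $a'$. Thus $r$ is the symbol of an element $a-\hbar a'$ annihilating
$\psi$. At a point outside $L$ some such $r$ is non-zero, which gives the first
claim. At a point of $L$ there are $n$ of them with independent differentials.
Apply Lemma \ref{lem:wkb} in a chart in which $L$ is a graph. The resulting
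class $\eta$ is constant because $L$ is connected. The last claim follows from
Theorem \ref{th:trivial}.
\end{proof}

Put $A=\Op(\alpha)$. It lies in $\Psi$ by (F1), and it commutes with
$\Sk(\Sig_1)$. By (Q5), $\la A\psi,\psi\ra$ has a positive limit. For
$C\in\Psi$ define
\[
I(C)=\frac{\la C\psi,\hat\phi\psi\ra}{\la A\psi,\psi\ra}.
\]

\begin{prop}[Integral formula]\label{pr:integral}
If $C$ is supported away from $L\cap\phi L$ then $I(C)\equiv0$. For
$x\in L\cap\phi L$ there is a real analytic function $S$ on a neighborhood of
$0\in\R^n$, with $dS(0)=0$ and $S(0)$ equal modulo $\Z$ to the Chern-Simons
invariant of $x$, such that
\begin{equation}\label{integral}
I(C)\equiv\int b(q,\hbar)\,e^{2\pi i\kappa S(q)}\,dq
\end{equation}
for all $C$ supported near $x$. The amplitude $b$ has an expansion in powers of
$\hbar$, whose coefficients depend continuously on the symbol of $C$. Every
smooth function supported near $0$ occurs as an amplitude.
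\end{prop}

\begin{proof}
The first claim follows from Lemma \ref{lem:psi} and a partition of unity.
Choose analytic Darboux coordinates at $x$ in which $L$ and $\phi L$ are graphs
$p=dS_0$ and $p=dS_1$, with $S_0$, $S_1$ representing $s$, $\phi s$. By Lemma
\ref{lem:psi}, near $x$
\[
B\psi\equiv a\,e^{2\pi i\kappa S_0}\otimes v,\qquad
B\hat\phi\psi\equiv a'e^{2\pi i\kappa S_1}\otimes v,
\]
with the same vector $v$. Hence $\la C\psi,\hat\phi\psi\ra$ is $\|v\|^2$ times
an integral \eqref{integral} with $S=S_0-S_1$. The leading amplitude is
$a_0\overline{a_0'}$ times the restriction to $L$ of the principal symbol of
$C$. By induction on the order, any amplitude can be achieved.

Apply this with $\phi$ replaced by the identity, to the pieces of $A$ under a
partition of unity. All leading terms are non-negative and one is positive. So
$\la A\psi,\psi\ra\equiv\epsilon\|v\|^2$ with $\epsilon\in\E$, and the factor
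$\|v\|^2$ cancels in $I(C)$.
\end{proof}

Let $Z_\kappa(Y,a)$ be the Reshetikhin-Turaev invariant of $a\in\Sk(Y)$,
normalized by $Z_\kappa(S^1\times S^2)=1$.

\begin{theorem}[Asymptotic expansion]\label{th:expansion}
For every $Y$ and $G$ there is an integer $D$ such that, for all $a\in\Sk(Y)$,
\[
Z_\kappa(Y,a)\sim\sum_{c\in\CS(Y)}e^{2\pi i\kappa c}
\sum_{\nu}\sum_{l=0}^{n-1}z_{c,\nu,l}(a)\,\kappa^\nu(\log\kappa)^l ,
\]
where $\nu\in\frac1D\Z$ and $\nu\le\frac12(g-1)\dim G$.
\end{theorem}

\begin{proof}
By (S2) we may assume $a\in\Sk(\Sig_1)$. In the notation of (Q4) we have
$\psi=\psi_1\otimes\psi_2$, and $A$ acts on the second factor. Hence
\begin{equation}\label{factor}
I(aA)=\la a\psi_1,\hat\phi\psi_1\ra .
\end{equation}
By the gluing axiom, $Z_\kappa(Y,a)$ is this number times
$Z_\kappa(S^3)^{1-g}$, up to $\E$. Moreover
$Z_\kappa(S^3)\in\kappa^{-\dim G/2}\E$. Now cut $aA$ into finitely many pieces
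and apply Proposition \ref{pr:integral} and the expansion \eqref{malgrange} in
the Appendix.
\end{proof}

\begin{remark}
We do not identify the leading coefficients with Reidemeister torsions. Nor do
we exclude cancellations between components for a particular $a$, such as the
empty graph. The next section shows that no component is invisible to all $a$.
\end{remark}

\section{Lower bounds for skein modules}

\subsection{Components of the moduli space}

\begin{theorem}[Lower bound]\label{th:bound}
Let $Y$ be a closed, connected, oriented 3-manifold and $G$ a compact, simple,
simply connected Lie group. Then $d_G(Y)$ is at least the number of connected
components of $M(Y)$. In particular $d_G(Y)\ge1$.
\end{theorem}

\begin{proof}
Let $M_1,\ldots,M_m$ be the components, regarded as subsets of $M(\Sig_1)$. Let
$\chi_j$ be a function of the variables of $\Sig_1$ which equals $1$ near $M_j$
and $0$ near the other components. Put $A_j=\Op(\chi_j)A$ and
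\[
Z_j(a)=I(aA_j),\qquad a\in\Sk(\Sig_1).
\]

We first show that $Z_j$ descends to $\Sk(Y)$, modulo negligible sequences. By
(S2), $\Sk(Y)=\Sk(\Sig_1)/(I_0+I_1)$. If $a\in I_1$ then
$a^*\hat\phi\psi=0$, so $Z_j(a)=0$. If $a\in I_0$ then $a\psi=0$, so
\[
Z_j(a)=I\big([a,\Op(\chi_j)]A\big).
\]
The operator on the right is supported where $\chi_j$ is not locally constant.
By (F2) this is away from $L\cap\phi L$, and hence $Z_j(a)\equiv0$.

Next we show that $Z_j(a)$ is not negligible for some $a$. Suppose the
contrary, and let $b\in\Sk(\Sig)$. The vectors $A_j\psi$ and $\hat\phi\psi$ lie
in $V^0$, so (Q4) gives
\[
I(bA_j)=\sum_iZ_j(b_i)\,
\frac{\la b_i'A\psi_2,\psi_2\ra}{\la A\psi_2,\psi_2\ra}\equiv0 .
\]
By Proposition \ref{pr:integral} and \eqref{malgrange}, the functional
$f\mapsto I(\Op(f)A_j)$ on $C^\infty(\R^d)$ has an asymptotic expansion whose
coefficients are compactly supported distributions. We have just seen that they
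vanish on polynomials. Hence they vanish identically. By (F2) there is a point
$x\in L\cap\phi L$ over $M_j$ at which $A_j$ is invertible. Every $C$ supported
near $x$ is then an asymptotic sum $\sum\hbar^l\Op(f_l)A_j$, so $I(C)\equiv0$.
Thus the integral \eqref{integral} is negligible for all amplitudes. This
contradicts Lemma \ref{lem:nonvanishing}.

Now let $f$ depend only on the variables of $\Sig_1$. The expansion of
$I(\Op(f)A_j)$ has a single phase $c_j$, and its coefficients are distributions
supported on $M_j$. By the previous paragraph and \eqref{polyexp} they are not
all zero. Let $T_j$ be the leading one, so that
\[
I(\Op(f)A_j)=e^{2\pi i\kappa c_j}\kappa^{\nu_j}(\log\kappa)^{l_j}
\big(T_j(f)+o(1)\big).
\]
The $T_j$ have disjoint supports, so there are polynomials $p_i$ with
$T_j(p_i)=\delta_{ij}$. Consider the skeins $u_i=\Op(p_i)$. Suppose that
$\sum r_iu_i=0$ in $\Sk(Y)$, with $r_i\in R$ not all zero. Applying $Z_j$ gives
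\[
\sum_ir_i(\hbar)\big(\delta_{ij}+o(1)\big)\equiv0 .
\]
This is impossible if $r_j$ has the smallest order of vanishing among the
$r_i$. Hence $u_1,\ldots,u_m$ are linearly independent.
\end{proof}

\begin{example}
For $G=\SU(2)$ and a lens space $L(p,q)$, the moduli space consists of
$\lfloor p/2\rfloor+1$ points. This is the dimension of the skein module
\cite{HP1}, so the bound is attained.
\end{example}

\subsection{The Kauffman bracket}
Let $G=\SU(2)$. To deal with hyperbolic manifolds we need a supplement for
complex characters. It is elementary, and close in spirit to \cite{DKS,GuS}.

\begin{prop}\label{pr:rigid}
Suppose $\pi_1Y$ has $m$ pairwise non-conjugate irreducible representations $x$
in $\SL(2,\C)$ with $H^1(Y,\Ad x)=0$. Then $d_{\SU(2)}(Y)\ge m$.
\end{prop}

\begin{proof}
Take a Heegaard surface of genus at least $2$. Let $\A$ be its skein algebra
and $N_0,N_1$ the skein modules of the handlebodies. They are free over $R$
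\cite{P}, and $\Sk(Y)=N_1\otimes_\A N_0$ by (S2). Fix one of the $x$. In
$\A/\hbar^l$ commutators are nilpotent, so the elements whose symbol is
non-zero at $x$ form an Ore set. Let $\A_l$, $N_{0,l}$, $N_{1,l}$ be the
localizations. They are flat over $R/\hbar^l$.

Modulo $\hbar$ they become the local rings at $x$ of a smooth variety and of
two smooth subvarieties of half its dimension. These subvarieties are
transverse because $H^1(Y,\Ad x)=0$. So the tensor product of their local rings
is $\C$, and the higher Tor groups vanish. Tensor a free resolution of
$N_{0,l}$ with $N_{1,l}$. We get a complex of flat $R/\hbar^l$-modules whose
reduction is exact in positive degrees. Its homology in degree zero,
$N_{1,l}\otimes_{\A_l}N_{0,l}$, is therefore free of rank one, generated by the
empty link.

Letting $l\to\infty$ we obtain an $R$-linear map $\Sk(Y)\to\C[[\hbar]]$ which
reduces to evaluation at $x$. Evaluations at distinct points are linearly
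independent.
\end{proof}

\begin{theorem}[Recognition of the 3-sphere]\label{th:sphere}
A rational homology sphere $Y$ has $d_{\SU(2)}(Y)=1$ if and only if $Y=S^3$.
\end{theorem}

\begin{proof}
It is well known that $d_{\SU(2)}(S^3)=1$. Let $Y\ne S^3$. The trivial
connection is isolated in $M(Y)$ because $H^1(Y,\R)=0$. So by Theorem
\ref{th:bound} any non-trivial homomorphism $\pi_1Y\to\SU(2)$ gives
$d_{\SU(2)}(Y)\ge2$. There is such a homomorphism if $H_1(Y,\Z)\ne0$.

Otherwise write $Y=Y_0\#Y_1$, where $Y_0\ne S^3$ is a prime integral homology
sphere. By geometrization $Y_0$ is Seifert fibered, toroidal or hyperbolic. In
the first two cases $\pi_1Y_0$ has an irreducible representation in $\SU(2)$,
by \cite{FS} and \cite{LPZ} respectively, and we are done.

In the hyperbolic case, lift the holonomy of $Y_0$ to $\SL(2,\C)$ and extend it
trivially over $Y_1$. This representation $x$ is irreducible. It is not
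conjugate to $\bar x$, since the traces of a cocompact Kleinian group are not
all real. By Calabi-Weil rigidity and the Mayer-Vietoris sequence,
$H^1(Y,\Ad x)=H^1(Y,\Ad\bar x)=0$. Now apply Proposition \ref{pr:rigid}.
\end{proof}

\begin{remark}
The hypothesis on homology cannot be dropped, since
$d_{\SU(2)}(S^1\times S^2)=1$ \cite{HP2}.
\end{remark}

\begin{appendix}
\section{Non-vanishing of oscillatory integrals}

Let $S$ be real analytic near $0\in\R^n$. For smooth $f$ supported near $0$
there is an expansion \cite{Ma,AGV}
\begin{equation}\label{malgrange}
\int f\,e^{i\tau S}\,dq\sim e^{i\tau S(0)}\sum_{\nu}\sum_{l=0}^{n-1}
T_{\nu,l}(f)\,\tau^{-\nu}(\log\tau)^l,\qquad\tau\to\infty .
\end{equation}
Here $\nu\ge0$ runs over rational numbers with a common denominator, and the
$T_{\nu,l}$ are distributions. The proof uses a resolution of singularities to
make $S-S(0)$ a monomial. The integral is negligible along $\tau=2\pi\kappa$ if
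and only if all $T_{\nu,l}(f)$ vanish.

For isolated singularities of the complexified function, the next statement
goes back to a conjecture of Palamodov, see \cite{Jd}. We need it without that
assumption.

\begin{lemma}\label{lem:nonvanishing}
If $dS(0)=0$, the distributions $T_{\nu,l}$ do not all vanish near $0$.
\end{lemma}

\begin{proof}
We may assume that $S(0)=0$ and that $S$ is not constant. Suppose that all
$T_{\nu,l}$ vanish near $0$.

We first pass to a sharp cutoff. Take a resolution in which $S$ and the
Jacobian are locally monomials, up to units. By Sard's theorem there is a small
$r_0$ which is a regular value of $|q|$ on every stratum of the divisor. Let
$\beta$ be a cutoff function on $\R$, equal to $1$ near $0$ and with small
support. For $r$ near $r_0$ consider
\[
\int_{|q|\le r}f\,\beta(S)\,e^{i\tau S}\,dq .
\]
Near the sphere, $|q|$ can be taken as one of the coordinates on the resolution
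which do not enter the monomials. So this integral has an expansion of the form
\eqref{malgrange}, uniformly in $r$ and with coefficients smooth in $r$.
Integrating against a test function of $r$ produces a smooth amplitude. Hence
all coefficients vanish, and by conjugation the same holds as $\tau\to-\infty$.
Let $\mu_f$ be the push-forward under $S$ of the measure $f\,dq$ on the ball
$|q|\le r_0$. We have shown that $\mu_f$ has a smooth density near $0$.

Now let $f$ lie in the Banach space of bounded holomorphic functions on the
complex ball of radius $2r_0$. By \cite{ClM}, the primitive of $\mu_f$ is a
polynomial in subanalytic functions and their logarithms. So on each side of
$0$ it is a finite sum of convergent Puiseux series times powers of $\log|t|$.
Being smooth, $\mu_f$ is analytic at $0$. The set of $f$ for which $\mu_f$
extends holomorphically to $|t|<1/m$ with bound $m$ is closed, convex and
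symmetric. By Baire's theorem there are $0<\delta<1$ and $C$ such that every
$\mu_f$ extends to $|t|<2\delta$ with bound $C\|f\|$.

Take $f=e^{-\epsilon\tau\,q\cdot q}$, so that
$\|f\|\le e^{4\epsilon r_0^2\tau}$, and consider
\[
J(\tau)=\int_{|q|\le r_0}e^{\tau(iS-S^2-\epsilon\,q\cdot q)}\,dq
=\int e^{\tau(it-t^2)}\,d\mu_f(t).
\]
The region $|t|\ge\delta$ contributes $O(e^{-\delta^2\tau})$. Replace the
segment $[-\delta,\delta]$ by the other three sides of the rectangle of height
$\delta/2$ above it. On these sides
$\operatorname{Re}(it-t^2)\le-\delta^2/4$. So for small $\epsilon$ the function
$J(\tau)$ decays exponentially.

On the other hand, the phase $S+iS^2+i\epsilon\,q\cdot q$ has positive
imaginary part except at $q=0$. There it has a critical point with
non-degenerate Hessian $S''(0)+2i\epsilon$. By stationary phase
\cite[Theorem 7.7.5]{H}, $\tau^{n/2}|J(\tau)|$ has a positive limit. This is a
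contradiction.
\end{proof}
\end{appendix}

\end{document}
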